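\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{question}[subsection]{Question}

\newcommand{\wh}{\widehat}
\newcommand{\Zp}{\mathbb{Z}/p\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Gowers' problem and the intermediate value theorem modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $G$ is a compact Abelian group and $f$ is a real function on $G$ with $|f|\geq 1$ and $\|\wh f\|_1=M$. We show that there is a subgroup of index $\exp(M\log^{O(1)}2M)$ on every coset of which the sign of $f$ is almost constant. The power of $M$ is best possible.

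It follows that a real function on $\Zp$ with mean zero and $\|\wh f\|_1\leq 1$ takes a value of size $O_\varepsilon((\log p)^{-1+\varepsilon})$. Green and Konyagin proved this with exponent $1/3$ in place of $1$. In particular, if $|A|=\lfloor p/2\rfloor$ then $|A\cap(A+x)|=p/4+O_\varepsilon(p(\log p)^{-1+\varepsilon})$ for some $x$. This is the correct exponent in a problem of Gowers.
\end{abstract}

\maketitle

\section{Introduction}

Our notation for the Fourier transform follows \cite{Rud,San}. A compact Abelian group $G$ carries the Haar probability measure $\mu_G$, its dual $\wh G$ is written additively, and $A(G)$ is the algebra of continuous functions $f$ for which
\begin{equation*}
\|f\|_{A(G)}:=\sum_{\gamma\in\wh G}|\wh f(\gamma)|
\end{equation*}
is finite. Implied constants are absolute unless a subscript says otherwise, and $p$ is an odd prime.

A bound on $\|f\|_{A(\Zp)}$ is a substitute for continuity, and one can ask how much of the intermediate value theorem it supports.

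\begin{question}\label{q}
Suppose that $f:\Zp\to\mathbb{R}$ has mean zero and $\|f\|_{A(\Zp)}\leq 1$. How close to $0$ must $f$ come?
\end{question}

The question originates with Gowers, who asked whether every $A\subset\Zp$ of size $\lfloor p/2\rfloor$ has a translate meeting it in $p/4+o(p)$ points. Green and Konyagin \cite[Theorem 1.3]{GK} showed that it does by proving the following.

\begin{theorem}\label{gk}
Suppose that $f:\Zp\to\mathbb{R}$ has mean zero. Then
\begin{equation*}
\min_x|f(x)|\ll\left(\frac{\log\log p}{\log p}\right)^{1/3}\|f\|_{A(\Zp)}.
\end{equation*}
\end{theorem}

The balanced function of an interval shows that the factor on the right cannot be smaller than a multiple of $1/\log p$. Green and Konyagin also constructed \cite[Theorem 1.7]{GK} sets of size $\lfloor p/2\rfloor$ with
\begin{equation}\label{example}
\big||A\cap(A+x)|-p/4\big|\gg\frac{p}{\log p\log\log p}\quad\text{for all }x,
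\end{equation}
and they asked for both gaps to be closed.

When $f$ is the balanced function of a dense set, Question \ref{q} is Littlewood's problem modulo $p$, and there Sanders \cite{San} raised the exponent from $1/3$ to $1/2$. His gain comes from a version of Chang's theorem, and depends on $\|f\|_\infty$ being much smaller than $\|f\|_{A(\Zp)}$. In Gowers' problem these norms are comparable, and we know of no earlier improvement of Theorem \ref{gk}.

We close both gaps up to a power of $\log\log p$.

\begin{theorem}\label{main}
Suppose that $f:\Zp\to\mathbb{R}$ has mean zero. Then
\begin{equation*}
\min_x|f(x)|\ll\frac{(\log\log p)^{29}}{\log p}\|f\|_{A(\Zp)}.
\end{equation*}
\end{theorem}

\begin{corollary}\label{gowers}
Suppose that $A,B\subset\Zp$. Then there is some $x$ such that
\begin{equation*}
\left||A\cap(B+x)|-\frac{|A||B|}{p}\right|\ll\frac{p(\log\log p)^{29}}{\log p}.
\end{equation*}
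\end{corollary}

These follow from a structure theorem which holds in every compact Abelian group.

\begin{theorem}\label{structure}
Suppose that $G$ is a compact Abelian group and $f\in A(G)$ is real-valued with $|f|\geq 1$. Write $M:=\|f\|_{A(G)}$. Then there is an open subgroup $H$ with
\begin{equation*}
\log|G:H|\ll M(\log 2M)^{29}
\end{equation*}
such that, on each coset of $H$, the function $f$ has one sign outside a set of relative measure at most $(10M)^{-2}$. In particular $|f\ast\mu_H|\geq 1/2$.
\end{theorem}

The function equal to $1$ on half of $\Zp$, taken to be an interval, and to $-1$ elsewhere shows that the bound cannot be $o(M)$. The theorem is a relative of the quantitative idempotent theorem \cite{GS,SanC}, but $f$ is not assumed to be close to integer-valued, and its only upper bound is $|f|\leq M$. The conclusion has the same form as the stable arithmetic regularity lemma of Terry and Wolf \cite{TW}; see also Conant \cite{Con}.

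The paper is organised as follows.
\begin{itemize}
\item \S\S\ref{reduction}--\ref{model}: We reduce Theorem \ref{structure} to a statement about finite groups and describe the idea in a model setting.
\item \S\S\ref{ferro}--\ref{local}: We replace Bohr sets by Gibbs measures, and construct one for which the spectrum of $f$ behaves like a set of independent characters.
\item \S\S\ref{walk}--\ref{final}: We use a random walk to prove the finite statement, and then deduce Theorem \ref{main}.
\end{itemize}

\section{Reduction to finite groups}\label{reduction}

\begin{proposition}\label{finite}
Suppose that $P$ is a sufficiently large integer, $G$ is a finite Abelian group with $\log|G|\leq P$, and $f:G\to\mathbb{R}$ has $|f|\geq1$ and $\|f\|_{A(G)}\leq P/2$. Then there is a subgroup $H$ with
\begin{equation*}
\log|G:H|\ll\|f\|_{A(G)}(\log P)^{29},
\end{equation*}
on each coset of which $f$ has one sign outside a proportion at most $P^{-3}$.
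\end{proposition}

\begin{proof}[Proof of Theorem \ref{structure}, given Proposition \ref{finite}]
If $f$ has one sign on a coset of $H$ outside a proportion $(10M)^{-2}$, then $1\leq|f|\leq M$ shows that $f\ast\mu_H$ has that sign there and has modulus at least $1/2$.

By uniform continuity the sign of $f$ is invariant under an open subgroup $H_0$. Let $P_*$ be a large absolute multiple of $M(\log 2M)^{29}$. Then for every integer $P\geq P_*$ the proposition applies to functions of norm at most $2M$, and gives $\log|G:H|\leq P/2-1$.

Given $H_i$, put $P_i:=\lceil\log|G:H_i|\rceil$ and stop if $P_i<P_*$. Otherwise apply the proposition to $2f\ast\mu_{H_i}$ on $G/H_i$, obtaining $H_{i+1}\geq H_i$ with $P_{i+1}\leq P_i/2$. By induction $f$ has one sign on each coset of $H_i$ outside a proportion
\begin{equation*}
\sum_{h<i}P_h^{-3}\leq 2P_*^{-3}\leq(10M)^{-2}.
\end{equation*}
Thus $|2f\ast\mu_{H_i}|\geq1$, as each step requires, and the last subgroup has the desired properties.
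\end{proof}

To prove Proposition \ref{finite} we first make $f$ sparse by the usual sampling argument (see \cite{BS}, for example). Choose $P^4$ characters independently with probabilities proportional to $|\wh f(\gamma)|$, and average the corresponding functions $\|f\|_{A(G)}\re(\wh f(\gamma)\gamma/|\wh f(\gamma)|)$. By Hoeffding's inequality the average differs from $f$ by more than $1/2$ at a given point with probability at most $2e^{-P^2/2}$. Since $|G|\leq e^P$, some average is uniformly within $1/2$ of $f$. Twice this average has the same sign as $f$ and has modulus at least $1$.

Consequently, until the end of \S\ref{walk} we may assume that $G$ is finite, $|f|\geq1$, and
\begin{equation}\label{sparse}
f=\sum_{\gamma\in S}\re(z_\gamma\gamma),\qquad |S|\leq P^4,\qquad m_\gamma:=|z_\gamma|\geq P^{-4}.
\end{equation}
For $T\subset S$ we write $m(T):=\sum_{\gamma\in T}m_\gamma$, and similarly for other weights, and $f_T$ is the part of the sum (\ref{sparse}) coming from $T$. From now on $M:=m(S)$, so $1\leq M\leq P$, and our goal is $\log|G:H|\ll M(\log P)^{29}$. All estimates assume that $P$ is large.

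\section{The argument in a model setting}\label{model}

This section is only motivation, and nothing later depends on it.

The arguments of \cite{GK,San} add characters to a Bohr set until $f$ is almost constant, in mean square, on every translate. For general $f$ this costs at least a multiple of $M^2$ characters. Indeed, if $\gamma_1,\dots,\gamma_N$ are independent characters on $\mathbb{F}_2^N$, then $N^{-1/2}\sum\gamma_i$ has norm $\sqrt N$, and it has variance at least $1/2$ on some coset of every subspace of codimension $N/2$. However, this function is nearly Gaussian, so it does not jump over the interval $(-1,1)$. We shall show that after adding about $M$ characters every local fluctuation of $f$ is Gaussian enough for the same conclusion.

Suppose that $G=\mathbb{F}_2^n$, and that $f$ has mean zero, variance $\sigma^2$ and small Fourier coefficients. Expanding the exponential and taking absolute values gives, roughly,
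\begin{equation*}
\Big|\int e^{\ii\xi f}d\mu_G\Big|\leq e^{-\xi^2\sigma^2}Z,\quad\text{where } Z:=\int\exp\Big(\xi\sum_\gamma|\wh f(\gamma)|\gamma\Big)d\mu_G.
\end{equation*}
For independent characters $Z\approx e^{\xi^2\sigma^2/2}$, and anything close to this gives Gaussian decay. If $Z$ is much larger, then some non-trivial character $v$ has an unexpectedly large mean $g$ when $\mu_G$ is weighted by the integrand of $Z$. Take $v$ with $g$ maximal. Then $\log Z\leq g\xi M$, while passing to the kernel of $v$ multiplies $Z$ by $1+g$. This suggests that the step can be repeated only about $\xi M$ times for each dyadic size of $g$.

To carry this out in a general group we need approximate subgroups whose Fourier transforms increase when a character is added. Gibbs measures have this property.

\section{Ferromagnetic measures}\label{ferro}

Write $c_\gamma:=\re\gamma$. For a vector $u=(u_\gamma)_{\gamma\in\wh G}$ of non-negative weights and a probability measure $\nu$, put
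\begin{equation*}
|u|:=\sum_\gamma u_\gamma,\quad e_u:=\exp\Big(\sum_\gamma u_\gamma c_\gamma\Big),\quad Z_\nu(u):=\int e_ud\nu,\quad\langle\phi\rangle_{\nu,u}:=\frac{\int\phi e_ud\nu}{Z_\nu(u)}.
\end{equation*}
The Fourier coefficients of $e_u$ are non-negative and sum to $e^{|u|}$. Our measures will all be even with $\wh\nu\geq0$. For these $Z_\nu(u)$ is non-decreasing in $\wh\nu$, and $Z_\nu(u)\geq1$ by Jensen's inequality.

Identifying measures with their mass functions, we call an even function $\nu:G\to[0,\infty)$ \emph{ferromagnetic} if, for every $x\in G$, the matrix
\begin{equation*}
N_x(y,z):=\nu(x+y+z)\nu(y-z)
\end{equation*}
is positive semi-definite. The next lemma is Ginibre's inequality \cite{Gin}. We give his argument in a form which also covers convolutions.

\begin{lemma}\label{ginibre}
The functions $e_u$ are ferromagnetic, as are products and convolutions of ferromagnetic functions. If $\nu$ is a ferromagnetic probability measure then
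\begin{equation*}
0\leq\frac{\partial}{\partial u_\gamma}\langle c_v\rangle_{\nu,u}\leq1\quad\text{for all }\gamma,v\in\wh G.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $x$, and let $h_\gamma(y):=\omega\gamma(y)$ where $\omega^2=\gamma(x)$. If $t=x+y+z$ and $t'=y-z$ then
\begin{align*}
c_\gamma(t)+c_\gamma(t')&=2\re h_\gamma(y)\re h_\gamma(z),\\
c_\gamma(t)-c_\gamma(t')&=-2\im h_\gamma(y)\im h_\gamma(z).
\end{align*}
The Schur product theorem handles products, and with the first identity it handles $e_u$. The map $(x,y,z)\mapsto(t,t')$ is $|G|$-to-one onto $G^2$, so the matrix belonging to $\nu\ast\nu'$ is
\begin{equation*}
\frac1{|G|}\sum_{x'}\sum_{y',z'}N_{x'}(y',z')N'_{x-x'}(y-y',z-z').
\end{equation*}
Writing $N_{x'}$ and $N'_{x-x'}$ as sums of matrices $\phi\otimes\phi$ and $\phi'\otimes\phi'$ expresses this as a positive combination of matrices $(\phi\ast\phi')\otimes(\phi\ast\phi')$.

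The derivative is the covariance of $c_\gamma$ and $c_v$ under the ferromagnetic probability measure $e_u\nu/Z_\nu(u)$, so it is at most $1$. If $N_x$ are the matrices of this measure, then by the second identity the covariance equals
\begin{equation*}
\frac2{|G|}\sum_x\sum_{y,z}N_x(y,z)\phi_x(y)\phi_x(z)\geq0,\quad\text{where }\phi_x:=\im h_\gamma\im h_v.\qedhere
\end{equation*}
\end{proof}

Suppose that $K$ is a large integer. For $k:\wh G\to\{0,1,\dots,K\}$ define
\begin{equation*}
W(k):=\int e^{-|k|}e_kd\mu_G,\qquad d\beta_k:=\frac{e^{-|k|}e_k}{W(k)}d\mu_G,\qquad\|v\|_k:=(1-\wh{\beta_k}(v))^{1/2}.
\end{equation*}
The measure $\beta_k$ takes the place of a Bohr cutoff and $W(k)$ that of its density; note that $\beta_k\leq W(k)^{-1}\mu_G$. Since $\sqrt2\|v\|_k=\|1-v\|_{L^2(\beta_k)}$, the function $\|\cdot\|_k$ is even and subadditive. It takes values in $[0,1]$, and by Lemma \ref{ginibre} it is non-increasing in $k$.

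\begin{lemma}\label{cost}
Suppose that $k$ and $k'$ differ only at $v$. Then $W(k')\geq W(k)/K$. Moreover
\begin{equation*}
\int e^{k_v(1-c_v)}d\beta_k\leq K,
\end{equation*}
and so $\|v\|_k^2\leq K^{-1}\log K$ if $k_v=K$.
\end{lemma}

\begin{proof}
Let $k^0$ be $k$ with its $v$th coordinate set to $0$. Expand $e^{Kc_v}$ in powers of $v$ and keep only the constant term, as we may since $\wh{\beta_{k^0}}\geq0$. This gives
\begin{equation*}
\frac{W(k')}{W(k^0)}\geq\int e^{-K(1-c_v)}d\beta_{k^0}\geq\frac1{2\pi}\int_{-\pi}^\pi e^{-K(1-\cos\vartheta)}d\vartheta\geq\frac1K.
\end{equation*}
The first claim follows because $W(k)\leq W(k^0)$. The integral in the second claim is $W(k^0)/W(k)$, and the last claim is Jensen's inequality.
\end{proof}

\section{Constructing the auxiliary measure}\label{aux}

We now fix the parameters. Put
\begin{equation*}
\ell:=\lceil\log P\rceil,\quad Q:=P^{30},\quad J:=\ell^6,\quad\theta:=\ell^{14},\quad\epsilon:=10^{-5}.
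\end{equation*}
Put $R_j:=Q^{-2(J+1-j)}$ for $1\leq j\leq J+1$, and for $1\leq j\leq J$ put
\begin{equation*}
\rho_j:=R_{j+1}/10,\qquad s_j:=(QR_j)^{-2}=Q^{4(J-j)+2}.
\end{equation*}
Finally let $K:=s_1^6$. Thus $s_j\rho_j^2=Q^2/100$, $\log K\ll\ell^7$ and $\theta M\leq P^2$. Let $\Delta$ be the set of characters $\gamma$ and $\gamma\pm\gamma'$ with $\gamma,\gamma'\in S$, so $|\Delta|\leq P^9$.

The following objects depend on $k$, which we drop from the notation. The measure \emph{at scale $j$} is the convolution power $\nu_j:=\beta^{\ast s_j}$. It is ferromagnetic, and $\wh{\nu_j}(v)=(1-\|v\|^2)^{s_j}$. Put
\begin{equation*}
\Omega_j:=\{t\in G:|1-v(t)|\leq P^{-20}\text{ for all }v\in\Delta\text{ with }\|v\|\leq4R_j\}.
\end{equation*}
We measure distance on $\wh G$ by the pseudometric $\min\{\|\gamma-v\|,\|\gamma+v\|\}$, and $B(v,r)$ is the set of $\gamma\in S$ at distance at most $r$ from $v$. For $b>0$ define weights $w=w^{j,b}$, supported on $S$, by
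\begin{equation*}
w_\gamma:=m_\gamma\min\left\{\theta,\frac{b}{m(B(\gamma,2\rho_j))}\right\}\quad\text{if }\|\gamma\|>2\rho_j,
\end{equation*}
and $w_\gamma:=0$ otherwise. These weights are non-increasing in $k$. Any $\gamma\in B(v,\rho_j)$ has $B(\gamma,2\rho_j)\supset B(v,\rho_j)$, so
\begin{equation}\label{cap}
w(B(v,\rho_j))\leq b\quad\text{for all }v\in\wh G.
\end{equation}
We write $w^v$ for $w$ with its entries on $B(v,\rho_j)$ set to $0$.

\begin{proposition}[Auxiliary measure]\label{measure}
There is a choice of $k$ for which $\log W(k)^{-1}\ll M\ell^{29}$ and the following hold for every $j\leq J$.
\begin{enumerate}
\item[(i)] $\nu_j(\Omega_j)\geq1-e^{-P^3}$.
\item[(ii)] If $b\in[P^{-5},1]$ is a power of $2$, $w=w^{j,b}$ and $\|v\|>\rho_j$, then
\begin{equation*}
\langle c_v\rangle_{\nu_j,w}\leq2b,\qquad\langle c_v\rangle_{\nu_j,w^v}\leq24\epsilon b,\qquad w(B(v,\rho_j))\leq3\epsilon.
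\end{equation*}
\end{enumerate}
\end{proposition}

The proof uses the following analogue of passing to the kernel of $v$.

\begin{lemma}\label{pin}
Suppose that $\|v\|_k>\rho_j$, and that $k'$ is $k$ with $k_v$ raised to $K$. Write $\nu$ and $\nu'$ for the corresponding measures at scale $j$. Then $\|v\|_{k'}\leq s_1^{-2}\leq\rho_j$, and for $|u|\leq\theta M$ we have
\begin{equation*}
Z_{\nu'}(u)\geq(1-Q^{-1})\int(1+c_v)e_ud\nu.
\end{equation*}
\end{lemma}

\begin{proof}
The first claim is immediate from Lemma \ref{cost}. Hence $\|\gamma\|_{k'}\leq\|\gamma\pm v\|_k+s_1^{-2}$ for every $\gamma$, and so $\wh{\beta_{k'}}(\gamma)\geq\wh{\beta_k}(\gamma\pm v)-3s_1^{-2}$. It follows that
\begin{equation*}
\wh{\nu'}(\gamma)\geq(1-6s_1^{-1})\wh\nu(\gamma\pm v)\quad\text{if }\|\gamma\pm v\|_k\leq\rho_j/2.
\end{equation*}
Also $\wh{\nu'}\geq\wh\nu$, and $\wh\nu\leq\eta:=e^{-Q^2/400}$ at every character of norm greater than $\rho_j/2$. If $\|\gamma\|_k\leq\rho_j/2$ then both of $\gamma\pm v$ are such characters, and otherwise $\gamma$ is one. In either case
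\begin{equation*}
\wh{\nu'}(\gamma)\geq(1-6s_1^{-1})\big(\wh\nu(\gamma)+\tfrac12\wh\nu(\gamma+v)+\tfrac12\wh\nu(\gamma-v)\big)-2\eta.
\end{equation*}
Sum this against the Fourier coefficients of $e_u$. The error $2\eta e^{\theta M}$ can be absorbed because $\int(1+c_v)e_ud\nu\geq Z_\nu(u)\geq1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{measure}]
For $j\leq J$ and powers of two $a,b$ with $P^{-5}\leq b\leq a\leq2$, put
\begin{equation*}
\Psi_{j,a,b}(k):=\min_{0\leq u\leq w^{j,b}}\big(a^{-1}\log Z_{\nu_j}(u)-|u|\big).
\end{equation*}
There are $O(\ell^8)$ of these functions, and they take values in $[-\theta M,0]$. Each is non-decreasing in $k$, since raising $k$ increases $\wh{\nu_j}$ and decreases $w^{j,b}$. Choose $k$ to maximise
\begin{equation}\label{functional}
\sum_{j,a,b}\Psi_{j,a,b}(k)+\frac{\epsilon}{\log K}\log W(k)+P^{-10}\sum_{v\in\Delta}\log(1+k_v).
\end{equation}
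The last term is at most $1$, so comparison with $k=0$ gives
\begin{equation*}
\log W(k)^{-1}\ll\ell^8\theta M\log K\ll M\ell^{29}.
\end{equation*}

For (i), suppose that $v\in\Delta$ has $\|v\|\leq4R_j$, and put $\lambda:=P^{-10}(4R_j)^{-2}$. We claim that $k_v+2\geq\lambda$. This is clear if $k_v=K$. Otherwise, raising $k_v$ by one reduces $\log W$ by at most $\|v\|^2$, by Jensen's inequality, and increases the last term of (\ref{functional}) by at least $P^{-10}/(k_v+2)$. The claim then follows from maximality.

Lemma \ref{cost} now gives $\int e^{\lambda(1-c_v)}d\beta\leq e^4K$. Since $1-\cos\vartheta\geq\vartheta^2/5$ on $[-\pi,\pi]$, we have
\begin{equation*}
|\arg v(t)|\leq P^2\lambda^{-1/2}=4P^7R_j
\end{equation*}
outside a set of $\beta$-measure at most $e^4Ke^{-P^4/5}$. Replace $\arg v(t)$ by $0$ on that set. The resulting random variable is symmetric, so by Hoeffding's inequality a sum of $s_j$ independent copies exceeds
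\begin{equation*}
P^2s_j^{1/2}\cdot4P^7R_j=4P^{-21}
\end{equation*}
in modulus with probability at most $2e^{-P^4/2}$. Hence the complement of $\Omega_j$ has $\nu_j$-measure at most $P^9(s_1e^4Ke^{-P^4/5}+2e^{-P^4/2})\leq e^{-P^3}$.

For (ii), fix $j$ and $b$ and drop $\nu_j$ from the notation. Let
\begin{equation*}
g:=\max\{\langle c_v\rangle_w:\|v\|>\rho_j\},
\end{equation*}
and let $a$ be the least power of $2$ with $a\geq\max\{2g,b\}$. Then $a\leq2$ and $a\leq\max\{4g,b\}$. By Lemma \ref{ginibre},
\begin{equation}\label{gbound}
\langle c_\gamma\rangle_u\leq g\leq a/2\quad\text{whenever }0\leq u\leq w\text{ and }\|\gamma\|>\rho_j.
\end{equation}
Take any $v$ with $\|v\|>\rho_j$, let $k'$ be as in Lemma \ref{pin}, and write $\Psi:=\Psi_{j,a,b}$. Since $\partial\log Z(u)/\partial u_\gamma=\langle c_\gamma\rangle_u$, the bound (\ref{gbound}) gives
\begin{equation}\label{before}
\Psi(k)\leq a^{-1}\log Z(w)-|w|\leq a^{-1}\log Z(w^v)-|w^v|-\tfrac12w(B(v,\rho_j)).
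\end{equation}

Every $\gamma\in B(v,\rho_j)$ has $\|\gamma\|_{k'}\leq2\rho_j$, so the weights belonging to $k'$ are at most $w^v$. If $w^v_\gamma>0$ then $\gamma$, $\gamma+v$ and $\gamma-v$ all have norm greater than $\rho_j$. Thus for $0\leq u\leq w^v$,
\begin{equation*}
\frac{\partial}{\partial u_\gamma}\log\int(1+c_v)e_ud\nu_j=\frac{\langle c_\gamma\rangle_u+\frac12\langle c_{\gamma+v}\rangle_u+\frac12\langle c_{\gamma-v}\rangle_u}{1+\langle c_v\rangle_u}\leq a.
\end{equation*}
So $a^{-1}\log\int(1+c_v)e_ud\nu_j-|u|$ is minimised over this box at $u=w^v$, and Lemma \ref{pin} gives
\begin{equation}\label{after}
\Psi(k')\geq a^{-1}\log Z(w^v)-|w^v|+a^{-1}\big(\log(1+\langle c_v\rangle_{w^v})-2Q^{-1}\big).
\end{equation}

In passing from $k$ to $k'$ the only term of (\ref{functional}) which can decrease is the middle one, and by Lemma \ref{cost} it loses at most $\epsilon$. Hence $\Psi(k')-\Psi(k)\leq\epsilon$. Combining this with (\ref{before}) and (\ref{after}),
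\begin{equation*}
\tfrac12w(B(v,\rho_j))+a^{-1}\log(1+\langle c_v\rangle_{w^v})\leq\tfrac32\epsilon.
\end{equation*}
Both terms are non-negative, so $w(B(v,\rho_j))\leq3\epsilon$ and $\langle c_v\rangle_{w^v}\leq3\epsilon a$. By (\ref{cap}) and Lemma \ref{ginibre} we then have $\langle c_v\rangle_w\leq3\epsilon a+b$. As $v$ was arbitrary, $g\leq3\epsilon\max\{4g,b\}+b$. Therefore $g\leq2b$ and $a\leq8b$, which proves (ii).
\end{proof}

This $k$ is fixed from now on.

\section{A structural result for the local Fourier spectrum}\label{local}

We first group the characters of $S$ into small, well-separated cells. At a given scale some characters are left over, but each character is left over at few scales.

Call $\gamma\in S$ \emph{central at scale $j$} if
\begin{equation}\label{central}
m(B(\gamma,R_{j+1}))<2m(B(\gamma,R_j))\quad\text{and}\quad\|\gamma\|,\|2\gamma\|\notin(R_j,R_{j+1}].
\end{equation}
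These balls have mass in $[P^{-4},P]$, so each $\gamma$ fails to be central at no more than $5\log_2P+2$ scales. This number is less than
\begin{equation*}
n:=8\ell.
\end{equation*}
The distance between two central characters cannot lie in $(2R_j,R_{j+1}/2]$. If it did, their $R_j$-balls would be disjoint and contained in both of their $R_{j+1}$-balls, contradicting (\ref{central}). Choose a maximal set of central characters at mutual distance greater than $2R_j$, and call them the \emph{centres} at scale $j$. They are in fact more than $R_{j+1}/2=5\rho_j$ apart.

We define successively coarser partitions $\mathcal{P}_j$ of $S$, starting with the partition $\mathcal P_0$ into singletons. For each centre at scale $j$, merge all the parts of $\mathcal P_{j-1}$ which come within $2R_j$ of it, and leave the other parts alone. We call the merged set $C$ a \emph{$j$-cell}, and write $\gamma_C$ for its centre. By induction the parts of $\mathcal P_{j-1}$ have diameter at most $R_j$, so the $j$-cells are disjoint and
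\begin{equation*}
B(\gamma_C,2R_j)\subset C\subset B(\gamma_C,3R_j).
\end{equation*}
Let $S_j$ be the union of the $j$-cells; it contains every character central at scale $j$. We record two consequences.
\begin{enumerate}
\item[(a)] Each $\gamma\in S$ lies outside $S_j$ for fewer than $n$ values of $j$.
\item[(b)] If $i<j$ then each $i$-cell is contained in $S_j$ or disjoint from it.
\end{enumerate}

A $j$-cell is \emph{low} if $\|\gamma_C\|\leq R_j$, and \emph{high} otherwise, in which case $\|\gamma_C\|>R_{j+1}$. A high cell is \emph{real} if $\|2\gamma_C\|\leq R_j$, and \emph{complex} otherwise, in which case $\|2\gamma_C\|>R_{j+1}$.

On $\Omega_j$ each character of a low cell is within $P^{-20}$ of $1$. Each character of a high cell is within $P^{-20}$ of $\gamma_C$ or of $\overline{\gamma_C}$, and if the cell is real then $\gamma_C$ is within $P^{-20}$ of $\{-1,1\}$. So for $y\in G$ and $t\in\Omega_j$,
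\begin{equation}\label{freeze}
f_C(y+t)=O(P^{-20}m(C))+\begin{cases}f_C(y)&\text{if $C$ is low,}\\ \re(\zeta_C(y)\gamma_C(t))&\text{if $C$ is high,}\end{cases}
\end{equation}
where $\zeta_C(y)$ does not depend on $t$, has $|\zeta_C(y)|\leq m(C)$, and is real when $C$ is real.

The next result is a local version of Rudin's inequality. It is important that its constants are close to $1/4$ and $1/2$, the values for independent complex and real characters.

\begin{proposition}\label{rudin}
Suppose that $0\leq\tau_C\leq\theta m(C)$ for each high $j$-cell $C$. Then $\tau_C\leq3\epsilon$ for each $C$, and
\begin{equation*}
\int\exp\Big(\sum_C\tau_Cc_{\gamma_C}\Big)d\nu_j\leq2\exp\Big(0.26\sum_{C\text{ complex}}\tau_C^2+0.51\sum_{C\text{ real}}\tau_C^2\Big).
\end{equation*}
\end{proposition}

\begin{proof}
If $\gamma$ lies in a high cell $C$, then $\|\gamma\|>2\rho_j$ and $B(\gamma,2\rho_j)\subset B(\gamma_C,R_{j+1})$. The latter ball has mass less than $2m(C)$, so
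\begin{equation}\label{enough}
w^{j,b}(C)\geq\min\{\theta m(C),b/2\}.
\end{equation}
Taking $b=1$ and $v=\gamma_C$ in Proposition \ref{measure}(ii) shows that $\theta m(C)\leq3\epsilon$.

We insert the cells into the exponential one at a time, in increasing order of $\tau_C$. Those with $\tau_C<P^{-5}$ contribute a factor of at most $e^{1/P}\leq2$ in total. Suppose that $\tau:=\tau_C\geq P^{-5}$, and write $\langle\cdot\rangle$ for the mean with respect to $\nu_j$ weighted by the exponential of the earlier terms. Inserting $C$ multiplies the integral by $\langle\exp(\tau c_{\gamma_C})\rangle$.

Let $b\in[2\tau,4\tau)$ be a power of $2$ and let $w:=w^{j,b}$. By (\ref{enough}) there is some $0\leq u\leq w$, supported on the earlier cells, with $u(C')=\tau_{C'}$ for each of them. These cells miss $B(\gamma_C,\rho_j)$, so $u\leq w^{\gamma_C}$.

On $\Omega_j$ the exponents $\sum u_\gamma c_\gamma$ and $\sum\tau_{C'}c_{\gamma_{C'}}$ differ by at most $P^{-18}$. Both are everywhere at most $P^2$, and both exponentials have integral at least $1$. By Proposition \ref{measure}(i), then, $\langle c_v\rangle$ and $\langle c_v\rangle_{\nu_j,u}$ differ by at most $P^{-15}$ for every $v$. Lemma \ref{ginibre} and Proposition \ref{measure}(ii) now give
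\begin{equation*}
\langle c_{\gamma_C}\rangle\leq24\epsilon b+P^{-15}\leq97\epsilon\tau,
\end{equation*}
and, if $C$ is complex, $\langle c_{2\gamma_C}\rangle\leq2b+P^{-15}\leq25\epsilon$. Finally,
\begin{equation*}
\langle\exp(\tau c_{\gamma_C})\rangle\leq1+\tau\langle c_{\gamma_C}\rangle+\tfrac14\tau^2(1+\langle c_{2\gamma_C}\rangle)+\tau^3.
\end{equation*}
This is at most $1+0.26\tau^2$ if $C$ is complex, and at most $1+0.51\tau^2$ if $C$ is real.
\end{proof}

\begin{corollary}\label{gauss}
Suppose that $L=\sum_C\re(\zeta_C\gamma_C)$, where $C$ ranges over some high $j$-cells, $|\zeta_C|\leq m(C)$, and $\zeta_C$ is real when $C$ is real. Write $V:=\sum_C|\zeta_C|^2$.
\begin{enumerate}
\item[(i)] If $\lambda\in[-\theta,\theta]$ then $\int e^{\lambda L}d\nu_j\leq2e^{\lambda^2V}$.
\item[(ii)] If $\xi\in[-\theta/2,\theta/2]$ then $e^{\ii\xi L}=\Pi e^E$, where $|\Pi|\leq1$, $\|E\|_{A(G)}\leq3|\xi|M$, $|E|\leq1$ on $\Omega_j$, and
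\begin{equation*}
\Big|\int\Pi\phi\,d\nu_j\Big|\leq3e^{-\xi^2V/5}\|\phi\|_{A(G)}\quad\text{for all }\phi:G\to\mathbb{C}.
\end{equation*}
\end{enumerate}
\end{corollary}

\begin{proof}
Write $\phi\preceq\psi$ if $|\wh\phi|\leq\wh\psi$. This relation is preserved by products. Since $\wh{\nu_j}\geq0$, it implies $|\int\phi v\,d\nu_j|\leq\int|\psi|d\nu_j$ for every character $v$. Part (i) follows from Proposition \ref{rudin}, because
\begin{equation*}
e^{\lambda L}\preceq\exp\Big(\sum_C|\lambda\zeta_C|c_{\gamma_C}\Big).
\end{equation*}

For (ii) we define a factor $\Pi_C$ for each cell. Write $c:=c_{\gamma_C}$ and $\tau:=|\xi\zeta_C|\leq3\epsilon$.

If $C$ is complex, put $\Pi_C:=\exp(\ii\xi\re(\zeta_C\gamma_C))$. Then
\begin{equation*}
\Pi_C\preceq e^{-\tau^2/2}e^{1.01\tau c}.
\end{equation*}
To see this, expand both sides as Laurent series in $\gamma_C$. The constant terms are $1-\tau^2/4+O(\tau^4)$ and $1-(1/2-1.01^2/4)\tau^2+O(\tau^4)$. Every other coefficient of $\Pi_C$ is bounded by that of $e^{\tau c}$, and hence by $1/1.01$ times that of $e^{1.01\tau c}$.

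If $C$ is real, put $\Pi_C:=\cos\tau\pm\ii c\sin\tau$, where the sign is that of $\xi\zeta_C$, and put $E_C:=\pm\ii\tau c-\log\Pi_C$. As a function of $c\in[-1,1]$, $E_C$ vanishes at both endpoints and has Lipschitz constant at most $3\tau$. Its power series shows that $\|E_C\|_{A(G)}\leq3\tau$. Moreover $\Pi_C\preceq\cos\tau+c\sin\tau$. This majorant is positive, and on $\Omega_j$, where $c^2\geq1-2P^{-20}$, the inequality $\log(1+x)\leq x-x^2/2+x^3/3$ gives
\begin{equation*}
\cos\tau+c\sin\tau\leq e^{-0.99\tau^2}e^{c\tan\tau}.
\end{equation*}

Let $\Pi$ be the product of all the $\Pi_C$, and let $E$ be the sum of the $E_C$ over the real cells. Only the last assertion remains, and we may assume that $\phi$ is a character. We must integrate the product of the majorants. On $\Omega_j$ apply Proposition \ref{rudin} with the weights $1.01\tau$ and $\tan\tau\leq1.01\tau$. Both $-0.5+0.26\cdot1.01^2$ and $-0.99+0.51\cdot1.01^2$ are less than $-1/5$, so the contribution is at most $2e^{-\xi^2V/5}$. The complement of $\Omega_j$ contributes at most $e^{P^2-P^3}$, which is less than $e^{-\xi^2V/5}$ because $\xi^2V\leq\theta M\leq P^2$.
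\end{proof}

\section{The proof of Proposition \ref{finite}}\label{walk}

Fix $x\in G$, and let $t_1,\dots,t_{s_1}$ be independent with law $\beta$. Put
\begin{equation*}
y:=x+t_1+\dots+t_{s_1}\quad\text{and}\quad y_j:=x+t_1+\dots+t_{s_1-s_j},
\end{equation*}
and let $\F_j$ be the $\sigma$-algebra generated by $t_1,\dots,t_{s_1-s_j}$. Then $y-y_j$ has law $\nu_j$ and is independent of $\F_j$. We shall show that, with very high probability, the sign of $f(y)$ is decided before the walk ends. Put $\kappa:=\ell^8$.

If $T$ is a union of $i$-cells, define
\begin{equation*}
X_i(T):=f_T(y)-\sum_{C\subset T\text{ low}}f_C(y_i)\quad\text{and}\quad V_i(T):=\sum_{C\subset T\text{ high}}|\zeta_C(y_i)|^2,
\end{equation*}
where the sums are over $i$-cells. We have $|X_i(T)|\leq2M$. So (\ref{freeze}), Proposition \ref{measure}(i) and Corollary \ref{gauss}(i) give
\begin{equation}\label{mgf}
\E\big(e^{\lambda X_i(T)}\mid\F_i\big)\leq3e^{\lambda^2V_i(T)}\quad\text{for }|\lambda|\leq\theta.
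\end{equation}

The characters left over at scale $j$ will be controlled by the cells of earlier scales. By a \emph{pair} $(I,j)$ we mean a set $I$ of $n$ scales together with a scale $j>\max I$. Given a pair and $i\in I$, let $T_i$ be the set of $\gamma\in S_i$ which lie in no $S_h$ with $h\in I\cup\{j\}$ and $h>i$. By (a) the sets $T_i$ partition $S\setminus S_j$, and by (b) each $T_i$ is a union of $i$-cells. Put
\begin{equation*}
r(I,j):=\sum_{i\in I}V_i(T_i)\quad\text{and}\quad\sigma_j^2:=\max\{V_j(S_j),10^{-4}\kappa^{-1}\}.
\end{equation*}
We call the pair \emph{dominant} if $r(I,j)\leq\sigma_j^2/(400n\ell)$. We call it \emph{typical} if
\begin{equation*}
\E\big(e^{\lambda X_i(T_i)}\mid\F_j\big)\leq e^{\kappa+\lambda^2V_i(T_i)}\quad\text{for all }i\in I\text{ and }|\lambda|\leq\theta.
\end{equation*}
Both are $\F_j$-measurable events.

\begin{lemma}\label{pigeon}
There is always a dominant pair, and with probability at least $1-e^{-0.9\kappa}$ every pair is typical.
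\end{lemma}

\begin{proof}
Suppose that for some outcome no pair is dominant. Let $I$ be a set of $n$ scales with $\sigma_i^2\leq V$ for all $i\in I$. By (a),
\begin{equation*}
\sum_{j>\max I}r(I,j)\leq n\sum_{i\in I}V_i(S_i)\leq n^2V.
\end{equation*}
So among the $800n^3\ell+n$ scales following $I$ there are $n$ with $r(I,j)\leq V/(800n\ell)$. These pairs are not dominant, so these $n$ scales have $\sigma_j^2\leq V/2$. Start with $I=\{1,\dots,n\}$ and $V=P^2$, and repeat this $4\ell$ times. We use $O(\ell^5)\leq J$ scales, and reach one with $\sigma_j^2\leq2^{-4\ell}P^2<10^{-4}\kappa^{-1}$. This is a contradiction.

For the second claim, fix a pair, $i\in I$ and $\lambda$. By (\ref{mgf}) and Markov's inequality,
\begin{equation*}
\E\big(e^{\lambda X_i(T_i)}\mid\F_j\big)\leq e^{\kappa-1+\lambda^2V_i(T_i)}
\end{equation*}
except with probability $3e^{1-\kappa}$. It suffices to have this for $\lambda\in P^{-2}\mathbb{Z}$, since rounding $\lambda$ towards $0$ changes $\lambda X_i(T_i)$ by at most $1$. There are at most $J^{n+1}nP^3=e^{O(\ell^2)}$ choices in all.
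\end{proof}

The next lemma contains the essential use of the hypothesis $|f|\geq1$.

\begin{lemma}\label{decided}
Suppose that $(I,j)$ is dominant and typical. Then, conditionally on $\F_j$, one of the two signs is taken by $f(y)$ with probability at least $1-e^{-\kappa}$.
\end{lemma}

\begin{proof}
All probabilities are conditional on $\F_j$. Write $\sigma:=\sigma_j$ and $t:=y-y_j$, and let $L:=\sum_C\re(\zeta_C(y_j)\gamma_C)$, the sum being over all high $j$-cells. Let $f_0$ be the sum of the constants subtracted in defining $X_j(S_j)$ and the $X_i(T_i)$, so $|f_0|\leq M$. Then
\begin{equation*}
f(y)=f_0+L(t)+D(t),\quad\text{where }D=\sum_{i\in I}X_i(T_i)+\big(X_j(S_j)-L\big).
\end{equation*}
The first equation shows that $\|D\|_{A(G)}\leq3M$. By (\ref{freeze}) the last bracket is $O(P^{-19})$ on $\Omega_j$. Applying H\"older's inequality to the other $n$ terms, and using that the pair is typical and dominant, we get
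\begin{equation}\label{remainder}
\E e^{\lambda|D|}\leq3\exp\Big(\kappa+\frac{\lambda^2\sigma^2}{400\ell}\Big)\quad\text{for }0\leq\lambda\leq\theta/n.
\end{equation}
With Corollary \ref{gauss}(i) and the Cauchy--Schwarz inequality, this gives $\E e^{\lambda|L+D|}\leq e^{\kappa+3\lambda^2\sigma^2}$ for $0\leq\lambda\leq\theta/(2n)$. Taking $\lambda=\sqrt\kappa/\sigma\leq100\kappa$, we find that
\begin{equation}\label{tail}
\mathbb{P}(|f(y)-f_0|\geq U)\leq e^{-\kappa},\quad\text{where }U:=6\sigma\sqrt\kappa\leq P^2.
\end{equation}
If $|f_0|\geq U$ we are done, so suppose for a contradiction that $|f_0|<U$. Since $|f|\geq1$, (\ref{tail}) forces $U>1/2$, and in particular $\sigma^2=V_j(S_j)$.

We first bound the characteristic function $\varphi(\xi):=\E e^{\ii\xi f(y)}$ for $|\xi|\leq\Theta:=\ell^{12}$. By Corollary \ref{gauss}(ii) we have $e^{\ii\xi(L+D)}=\Pi e^{E'}$, where $E':=E+\ii\xi D$ and $\|E'\|_{A(G)}\leq P^2$. By (\ref{remainder}) with $\lambda=3|\xi|$, and Proposition \ref{measure}(i),
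\begin{equation*}
\E e^{3|E'|}\leq70\exp\Big(\kappa+\frac{\xi^2\sigma^2}{40\ell}\Big).
\end{equation*}
Let $q:=\lfloor\xi^2\sigma^2/(20\ell)\rfloor$. The Taylor polynomial of $e^{E'}$ of degree $q$ has $A(G)$-norm at most $eP^{2q}\leq e^{1+\xi^2\sigma^2/10}$, and it differs from $e^{E'}$ pointwise by at most $e^{-q-1}e^{3|E'|}$. Hence
\begin{equation}\label{decay}
|\varphi(\xi)|\leq3e^{1-\xi^2\sigma^2/10}+e^{-q-1}\E e^{3|E'|}\leq\exp\Big(2\kappa-\frac{\xi^2\sigma^2}{40\ell}\Big).
\end{equation}

Let $Y$ be the sum of $f(y)$ and an independent centred Gaussian of variance $\Theta^{-1}$. By Fourier inversion the density of $Y$ is uniformly within $e^{-\Theta/2}$ of the real function
\begin{equation*}
h(u):=\frac1{2\pi}\int_{-\Theta}^\Theta\varphi(\xi)e^{-\xi^2/(2\Theta)}e^{-\ii\xi u}d\xi.
\end{equation*}
Since $|f|\geq1$, that density is at most $\Theta^{1/2}e^{-\Theta/8}$ on $[-1/2,1/2]$, and so $|h|\leq e^{-\Theta/9}$ there. On the other hand, with $d:=\ell^{10}$, (\ref{decay}) gives
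\begin{equation*}
\|h^{(d)}\|_\infty\leq\Theta e^{2\kappa}(20\ell d/\sigma^2)^{d/2}.
\end{equation*}
Interpolate $h$ at $d$ equally spaced points of $[-1/2,1/2]$, including the endpoints. If $|u|\leq4U$ then $u$ is within $5U$ of every node, and the Lagrange basis polynomials at $u$ have absolute sum at most
\begin{equation*}
\frac{(10U(d-1))^{d-1}}{(d-1)!}\leq(10eU)^d.
\end{equation*}
Therefore
\begin{align*}
|h(u)|&\leq(10eU)^de^{-\Theta/9}+\frac{(5U)^d}{d!}\|h^{(d)}\|_\infty\\
&\leq\exp\big(O(\ell^{11})-\ell^{12}/9\big)+\Theta e^{2\kappa}\big(30e\sqrt{20/\ell}\big)^d.
\end{align*}
It follows that the density of $Y$ is at most $P^{-3}$ on $[-4U,4U]$, whence $\mathbb{P}(|Y|\leq4U)\leq8/P$. But this probability exceeds $1/2$ by (\ref{tail}), since $|f_0|<U$ and $U>1/2$. This is the required contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Let $y'$ be obtained from $y$ by resampling the last step $t_{s_1}$. Given any $\F_j$, the points $y$ and $y'$ have the same law. So Lemmas \ref{pigeon} and \ref{decided}, with a union bound over $j$, give
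\begin{equation*}
\mathbb{P}\big(f(y)f(y')<0\big)\leq e^{-0.9\kappa}+2Je^{-\kappa}\leq e^{-\kappa/2}.
\end{equation*}
By symmetry the same holds whichever step is resampled. Resampling all the steps in turn, we see that $f$ has opposite signs at two independent copies of $y$ with probability at most $s_1e^{-\kappa/2}$. This is at most $P^{-4}$ because $\log s_1\ll\ell^7$. Thus for every $x\in G$ there is a sign $\varsigma(x)$ with
\begin{equation}\label{sign}
\nu_1(\{t:\varsigma(x)f(x+t)<0\})\leq P^{-4}.
\end{equation}
Since $1\leq|f|\leq P$, it follows that $\varsigma\cdot(f\ast\nu_1)\geq1/2$ everywhere.

If $\|\gamma\|>4R_2$ then $\wh{\nu_1}(\gamma)\leq e^{-16Q^2}$. So for $t\in\Omega_2$ and every $x$,
\begin{equation*}
|f\ast\nu_1(x+t)-f\ast\nu_1(x)|\leq\sum_{\gamma\in S}m_\gamma\wh{\nu_1}(\gamma)|1-\gamma(t)|\leq M\big(P^{-20}+2e^{-16Q^2}\big)<1.
\end{equation*}
Hence $\varsigma$ is invariant under the subgroup $H$ generated by $\Omega_2$. Since $\nu_1=\nu_2^{\ast Q^4}$, Proposition \ref{measure}(i) gives $\nu_1(H)\geq1-Q^4e^{-P^3}\geq1/2$. But $\nu_1\leq W(k)^{-1}\mu_G$, so
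\begin{equation*}
\log|G:H|\leq\log(2W(k)^{-1})\ll M\ell^{29}.
\end{equation*}
Finally, restrict (\ref{sign}) to $t\in H$ and average over $x$ in a coset of $H$. The proportion of that coset on which $\varsigma f<0$ is at most $P^{-4}/\nu_1(H)\leq P^{-3}$.
\end{proof}

\section{The proof of Theorem \ref{main} and concluding remarks}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $f$ does not vanish, and rescale so that $\min|f|=1$. Write $M:=\|f\|_{A(\Zp)}$ and apply Theorem \ref{structure}. Since $f$ has mean zero and $|f\ast\mu_H|\geq1/2$, the subgroup $H$ is proper, and hence trivial. Thus $\log p\ll M(\log2M)^{29}$. Either $M\geq\log p$ or $\log2M\ll\log\log p$, and in both cases $M\gg\log p/(\log\log p)^{29}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gowers}]
The function $x\mapsto|A\cap(B+x)|/p-|A||B|/p^2$ has mean zero. By the Cauchy--Schwarz inequality and Parseval's theorem its norm is at most $\sum_\gamma|\wh{\chi_A}(\gamma)||\wh{\chi_B}(\gamma)|\leq1$, so Theorem \ref{main} applies.
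\end{proof}

There is nothing special about the mean. The same argument, applied to $f-\lambda$, shows that $f$ comes equally close to every $\lambda$ for which both $\{f>\lambda\}$ and $\{f<\lambda\}$ have density greater than $1/100$. Applied to $\chi_A-\alpha$, where $A$ has density $\alpha$, Theorem \ref{main} gives
\begin{equation*}
\|\chi_A\|_{A(\Zp)}\gg\min\{\alpha,1-\alpha\}\frac{\log p}{(\log\log p)^{29}}.
\end{equation*}
So the exponent $1/2$ of \cite{San} becomes $1$, by an argument which uses only that the values on $A$ and on its complement are separated by a gap.

We have not tried to optimise the number $29$. The method loses a logarithm each time it pigeonholes over scales, so it does not decide whether (\ref{example}) is sharp, nor does it prove the following. This would give the bound $O(1/\log p)$ in Question \ref{q}, which Green and Konyagin suggested may be the truth.

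\begin{conjecture}
Suppose that $G$ is a compact Abelian group and $f\in A(G)$ is real-valued with $|f|\geq1$. Then there is an open subgroup $H$ with $\log|G:H|\ll\|f\|_{A(G)}$ and $|f\ast\mu_H|\geq1/2$.
\end{conjecture}

\end{document}
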